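\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\gend}[1]{\langle #1\rangle}
\newcommand{\normal}{\trianglelefteq}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Fus}{\mathcal{F}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Kbar}{\bar{K}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\lex}{\mathrm{lex}}
\newcommand{\olex}{\mathrm{olex}}

\begin{document}

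\title{The ZJ Theorem without the Z}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $p\geq7$, we show that the Thompson subgroup $J(S)$ itself is normal in every group of characteristic~$p$ with Sylow $p$-subgroup~$S$ that does not involve $\PSL_2(p)$. In particular it is normal in every $p$-solvable group with $O_{p'}(G)=1$. This holds for the order, rank, elementary and lexicographic versions of~$J$. Neither the bound on~$p$ nor the excluded group can be improved.
\end{abstract}

\maketitle

\noindent
When $p$ is odd and $\SL_2(p)$ is not involved in a group of characteristic~$p$, Glauberman's ZJ Theorem \cite{Glauberman} says that the center of the Thompson subgroup is normal. We ask when the passage to the center is needed. For $p\geq7$ it turns out that excluding $\PSL_2(p)$, in place of $\SL_2(p)$, already makes the whole Thompson subgroup normal. Throughout, groups are finite, $p$ is a prime and $S$ is a $p$-group.

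There are three parts. Theorem~\ref{ThmMain} is the result just described, and it has a consequence for the control of fusion. Theorem~\ref{ThmQuartic} lies behind it: $J(S)$ can fail to be normal only if some element acts nontrivially on a chief factor with minimal polynomial of degree at most four. Its proof is elementary and covers the $p$-solvable case. Theorem~\ref{ThmLinear} finds $\PSL_2(p)$ inside any linear group with such an element. This last step is the only one that uses the classification of finite simple groups.

\section{Introduction}
\label{SecIntro}

\noindent
For an abelian $p$-group $A$ put $\omega_i(A)=|\Omega_i(A)|$. We say that $A'$ \emph{dominates} $A$ if $\omega_i(A')>\omega_i(A)$ for every $i\geq1$. An abelian subgroup of~$S$ is \emph{undominated} if no abelian subgroup of~$S$ dominates it.

The Thompson subgroups $J_o(S)$, $J_r(S)$ and $J_e(S)$ are generated by, respectively, the abelian subgroups of largest order, the abelian subgroups of largest rank, and the elementary abelian subgroups of largest rank. Allcock \cite{Allcock} added two more. The generators of $J_\lex(S)$ are the abelian subgroups whose sequence $(\omega_1,\omega_2,\dots)$ is lexicographically largest. For $J_\olex(S)$ one makes the same comparison among the abelian subgroups of largest order. In all five cases the generating subgroups have largest rank or largest order, so they are undominated. Below, $J$ stands for any one of the five.

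\begin{theorem}
\label{ThmMain}
Let $p\geq7$, and let $G$ be a group with Sylow $p$-subgroup~$S$ and $C_G(O_p(G))\leq O_p(G)$. Assume that $G$ does not involve $\PSL_2(p)$. Then $O_p(G)$ contains every undominated abelian subgroup of~$S$. Consequently $J(S)=J(O_p(G))$ is characteristic in~$G$.
\end{theorem}

\begin{corollary}
\label{CorFusion}
Let $p\geq7$, and let $\Fus$ be a saturated fusion system on~$S$ in which no group $\Aut_\Fus(P)$ involves $\PSL_2(p)$. Then $J(S)$ is normal in~$\Fus$. In particular, $N_G(J(S))$ controls $p$-fusion in every group~$G$ that has $S$ as a Sylow $p$-subgroup and does not involve $\PSL_2(p)$.
\end{corollary}

The ZJ Theorem rests on a hypothesis about quadratic action. The corresponding hypothesis for~$J$ concerns quartic action. We call $G$ \emph{quartically stable} if, for each chief factor $V$ of~$G$ inside $O_p(G)$, every $x\in G$ with $[V,x,x,x,x]=1$ centralizes~$V$.

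\begin{theorem}[The ``J Theorem'']
\label{ThmQuartic}
Let $p\geq5$, and let $G$ be a group with Sylow $p$-subgroup~$S$ and $C_G(O_p(G))\leq O_p(G)$. If some undominated abelian subgroup of~$S$ is not contained in $O_p(G)$, then there are an undominated $A\leq S$ and a chief factor $V$ of~$G$ inside $O_p(G)$ such that
$$
[V,A]\neq1\qquad\text{and}\qquad[V,A,A,A,A]=1.
$$
So if $G$ is quartically stable, then $J(S)=J(O_p(G))$ is characteristic in~$G$.
\end{theorem}

\begin{corollary}
\label{CorSolvable}
Let $G$ be $p$-solvable with $O_{p'}(G)=1$ and Sylow $p$-subgroup~$S$. Assume that $p\geq7$, or that $p=5$ and $G$ has abelian Sylow $2$-subgroups. Then $J(S)$ is characteristic in~$G$.
\end{corollary}

Section~\ref{SecSharp} shows that these statements are sharp. The number four in Theorem~\ref{ThmQuartic} cannot be lowered. In Theorem~\ref{ThmMain} it would not suffice to exclude $\SL_2(p)$. And for $p=5$ there is a solvable group in which $J(S)$ is not normal.

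The closest earlier result that we know is due to Arad and Glauberman \cite{AG}, whose work gives the case of Corollary~\ref{CorSolvable} with $J=J_o$ and $G$ of odd order. For $p$-solvable groups in general, the standard conclusion is Thompson's factorization $G=C_G(Z(S))N_G(J(S))$ \cite{ThompsonFact}. The usual normal-$J$ theorem \cite[Theorem~7.6]{Isaacs} assumes $C_G(Z(S))=S$, which disposes of the first factor. Corollary~\ref{CorSolvable} says that for $p\geq7$ that factor is never needed. Later forms of the ZJ Theorem, such as those of K{\i}zmaz \cite{Kizmaz} and Allcock \cite{Allcock}, make subgroups of $Z(J(S))$ normal for various choices of~$J$. Other theorems use different subgroups, such as $K^\infty(S)$; see \cite{GlobalLocal} and Flavell's recent account \cite{Flavell}. Allcock records that the normality of $Z(J_r(S))$ in $p$-stable groups was not known. Our theorems give it for the groups they cover, but we do not address $p$-stable groups in general.

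For $p\geq5$, Glauberman \cite{Large} showed that \emph{some} abelian subgroup of largest order is normal in its normal closure in~$S$, and so acts cubically. That subgroup may well lie in $O_p(G)$ when others do not. The difficulty in proving $J(S)$ normal is that \emph{every} generator must be accounted for. So we stop the replacement process just before the abelian subgroup would begin to act trivially on a chosen chief factor. Theorem~\ref{ThmReplacement} describes the subgroup at that moment.

\section{Background and Notation}
\label{SecPreliminaries}

\noindent
We write $[x,y]=x^{-1}y^{-1}xy$, and longer commutators are left-normed. Modules are right modules. A group \emph{involves} $H$ if it has a subquotient isomorphic to~$H$. If an abelian $p$-group $A$ acts on an $\F_p$-space, then $\m$ denotes the augmentation ideal of $\F_pA$.

We need the Hall--Higman theorem \cite[Theorem~B]{HH} in this form. Let $H$ be a $p$-solvable linear group in odd characteristic~$p$, with $O_p(H)=1$. Then the minimal polynomial of an element of order~$p$ has degree at least $p-1$. The degree is~$p$ if $H$ has abelian Sylow $2$-subgroups.

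The next lemma is all that we use about undominated subgroups. The argument for its last part is the measuring argument of Chermak and Delgado \cite{CD}.

\begin{lemma}
\label{LemExchange}
Let $A\leq S$ be undominated and let $U\leq S$ be elementary abelian. Then
\begin{equation}
\label{EqExchange}
|U:U\cap A|\leq|A:C_A(U)|.
\end{equation}
Call $U$ \emph{tight} if equality holds.
\begin{enumerate}
\item\label{ItemFixed} $C_U(A)=U\cap A$.
\item\label{ItemTight} If $U$ is tight, then $UC_A(U)$ is undominated.
\item\label{ItemProduct} A product of tight subgroups of~$U$ that contain $U\cap A$ is tight.
\end{enumerate}
\end{lemma}

\begin{proof}
The abelian group $A^*=UC_A(U)$ is the direct product of $C_A(U)$ with a complement to $U\cap A$ in~$U$. So for all $i\geq1$,
$$
\omega_i(A^*)=|U:U\cap A|\,\omega_i(C_A(U))
\geq\frac{|U:U\cap A|}{|A:C_A(U)|}\,\omega_i(A).
$$
As $A^*$ does not dominate~$A$, this proves \eqref{EqExchange}. If $U$ is tight, then any group dominating $A^*$ dominates~$A$, which gives \eqref{ItemTight}. Applying \eqref{EqExchange} to $C_U(A)$ gives~\eqref{ItemFixed}.

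For \eqref{ItemProduct}, put $D=U\cap A$ and take two tight subgroups $W,W'$ between $D$ and~$U$. Then
\begin{align*}
|WW':D|\,|W\cap W':D|&=|A:C_A(W)|\,|A:C_A(W')|\\
&=|A:C_A(WW')|\,|A:C_A(W)C_A(W')|\\
&\geq|A:C_A(WW')|\,|A:C_A(W\cap W')|.
\end{align*}
Comparison with \eqref{EqExchange} for $WW'$ and $W\cap W'$ shows that both are tight.
\end{proof}

\section{Replacement}
\label{SecReplacement}

\noindent
In this section $p$ is odd, and $Z\leq Y$ are normal subgroups of~$S$ such that $Y$ has exponent~$p$ and $Y'\leq Z\leq Z(Y)$. We write $V=Y/Z$ and $Y'$ additively. The commutator induces an alternating bilinear map
$$
\beta:V\times V\to Y'.
$$
A subspace of~$V$ is \emph{isotropic} if $\beta$ vanishes on it.

\begin{theorem}[Replacement]
\label{ThmReplacement}
Among the undominated abelian subgroups of~$S$ that act nontrivially on~$V$, let $A$ be one with $|A\cap Y|$ as large as possible.
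\begin{enumerate}
\item\label{ItemIsotropic} If $v\in V$ and $v\m$ is isotropic, then $v\m^3=0$.
\item\label{ItemFour} If $A$ centralizes $Y'$, then $V\m^4=0$.
\end{enumerate}
\end{theorem}

We begin with the count underlying the replacement theorems of Thompson \cite{ThompsonRepl} and Timmesfeld \cite{Timmesfeld}.

\begin{lemma}
\label{LemCount}
Let $A\leq S$ be undominated and $y\in Y$. Suppose that $U=[y,A]$ is abelian, and put $D=U\cap A$ and $f(a)=[y,a]$. Then
\begin{equation}
\label{EqSymmetry}
[f(a),b]=[f(b),a]\qquad\text{for all }a,b\in A.
\end{equation}
Moreover $U$ is tight, and $f$ induces a bijection $A/C_A(U)\to U/D$.
\end{lemma}

\begin{proof}
We have
\begin{equation}
\label{EqCocycle}
f(ab)=f(b)f(a)^b=f(b)f(a)[f(a),b].
\end{equation}
So $A$ normalizes~$U$. Since $A$ and $U$ are abelian, interchanging $a$ and~$b$ yields \eqref{EqSymmetry}. The $f(b)$ generate~$U$, so $a\in C_A(U)$ if and only if $f(a)\in C_U(A)$. This last group is~$D$ by Lemma~\ref{LemExchange}\eqref{ItemFixed}. Now \eqref{EqCocycle} shows that $f(ab)\equiv f(b)$ modulo~$D$ exactly when $a\in C_A(U)$. So $f$ induces an injection $A/C_A(U)\to U/D$. By \eqref{EqExchange} it is a bijection, and $U$ is tight.
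\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmReplacement}]
\eqref{ItemIsotropic} Lift $v$ to $y\in Y$. The image of $U=[y,A]$ in~$V$ is $v\m$, so $U$ is abelian. We use $D$ and $f$ from the lemma, and set
$$
U_1=[U,A]D.
$$
For each $u\in U$, the lemma shows that $[u,A]$ is tight, and therefore so is $[u,A]D$. These groups generate~$U_1$. Hence $U_1$ is tight by Lemma~\ref{LemExchange}\eqref{ItemProduct}.

By \eqref{EqCocycle}, $f$ induces a homomorphism from $A$ onto $U/U_1$. Let $B$ be its kernel. Then $C_A(U)\leq B$ and $|A:B|=|U:U_1|$. The bijection of the lemma gives $U_1=f(B)D$.

Put $W=C_U(B)$, which contains~$D$. By \eqref{EqSymmetry}, $f(a)$ lies in~$W$ if and only if $a$ centralizes $f(B)$, that is, if and only if $a\in C_A(U_1)$. Because $U$ and $U_1$ are tight,
$$
|W:D|=|C_A(U_1):C_A(U)|=|U:U_1|=|A:B|.
$$
Also $B\leq C_A(W)$. So \eqref{EqExchange} forces $C_A(W)=B$, and $W$ is tight. Thus
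$$
A^*=WB
$$
is undominated. We have $W\cap B=D$, since $D\leq C_A(U)\leq B$. Therefore
$$
|A^*\cap Y|=|W:D|\,|B\cap Y|=|A:(A\cap Y)B|\,|A\cap Y|.
$$

Suppose first that $A\neq(A\cap Y)B$. Then $|A^*\cap Y|>|A\cap Y|$, so $A^*$ centralizes~$V$ by the choice of~$A$. Hence $f(B)\subseteq Z$ and $[U,A]\leq U_1\leq ZD$. As $A$ centralizes~$D$, we get $[U,A,A]\leq Z$. This says that $v\m^3=0$.

Now suppose that $A=(A\cap Y)B$. Since $f(A\cap Y)\subseteq Y'\leq Z$, we have $U\leq ZU_1=Z[U,A]D$. Taking commutators with~$A$ and passing to~$V$ gives $v\m^2=v\m^3$. Both are zero because $\m$ is nilpotent.

\eqref{ItemFour} Let $*$ be the involution of $\F_pA$ extending $a\mapsto a^{-1}$. The hypothesis says that $\beta$ is $A$-invariant, so $\beta(u\alpha,u')=\beta(u,u'\alpha^*)$ for $\alpha\in\F_pA$. If $\alpha\in\m$, then $\alpha^*\equiv-\alpha$ modulo~$\m^2$.

Assume $V\m^4\neq0$. Then some $w\in V$ has $w\m^4\neq0=w\m^5$. Choose $\gamma\in\m$ so that $v=w\gamma$ has $v\m^3\neq0$. For $\alpha,\alpha'\in\m$,
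$$
\beta(v\alpha,v\alpha')
=\beta(w,w\gamma\gamma^*\alpha^*\alpha')
=-\beta(w,w\gamma\gamma^*\alpha\alpha').
$$
The left side is antisymmetric in $\alpha,\alpha'$ and the right side is symmetric. As $p$ is odd, both vanish. So $v\m$ is isotropic, contradicting~\eqref{ItemIsotropic}.
\end{proof}

\section{Proof of the J Theorem}
\label{SecJ}

\begin{proof}[Proof of Theorem~\ref{ThmQuartic}]
Put $Q=O_p(G)$. We first dispose of the last sentence of the theorem. If all undominated subgroups of~$S$ lie in~$Q$, then the abelian subgroups defining $J(S)$ are the same as those defining $J(Q)$. So $J(S)=J(Q)$, which is characteristic in~$G$.

Now suppose that some undominated subgroup is not in~$Q$. Let $N$ be the normal closure in~$G$ of all the undominated subgroups of~$S$. It is not a $p$-group, so $L=O^p(N)$ is nontrivial. Since $C_G(Q)\leq Q$, the group $L$ does not centralize~$Q$. Choose $Y\normal G$ inside~$Q$, minimal subject to $[Y,L]\neq1$. Put
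$$
Z=C_Y(L)\qquad\text{and}\qquad V=Y/Z.
$$

{\it Step 1: $V$ is a chief factor of~$G$, and $Y$ and $Z$ are as in Section~\ref{SecReplacement}.}
By minimality, $Z$ contains every proper subgroup of~$Y$ that is normal in~$G$. So $V$ is a chief factor, and in particular is elementary abelian. If $[Y,L]$ were proper in~$Y$, we would have $[Y,L,L]=1$. Then $[Y,L]=1$, since $L$ is generated by $p'$-elements. So $Y=[Y,L]$.

From $[Z,L,Y]=1=[Y,Z,L]$, the three subgroups lemma gives $[Y,Z]=[L,Y,Z]=1$. Thus $Y'\leq Z\leq Z(Y)$, and $Y'$ is elementary abelian because $V$ is. As $p$ is odd, $y\mapsto y^p$ is a homomorphism $Y\to Z$. It commutes with the action of~$L$, which is trivial on~$Z$. So it kills $[Y,L]=Y$, and $Y$ has exponent~$p$.

\smallskip
Since $[V,L]=V$ and $C_G(V)\normal G$, some undominated subgroup of~$S$ acts nontrivially on~$V$. Choose one, $A$, as in Theorem~\ref{ThmReplacement}. By part \eqref{ItemFour} of that theorem, it remains only to show that $A$ centralizes~$Y'$. We may assume $Y'\neq1$. The radical of $\beta$ is then a proper $G$-submodule of~$V$, so it is zero. Also $\beta$ is $L$-invariant, because $Y'\leq Z$.

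Let $\Lambda$ be the subalgebra of $\End_{\F_p}(V)$ spanned by the image of~$L$. It is semisimple by Clifford's theorem, so its center $F$ is a product of finite fields. Since $\beta$ is nondegenerate and $L$-invariant, the map $l\mapsto l^{-1}$ induces an anti-automorphism $*$ of~$\Lambda$, with
$$
\beta(u\lambda,u')=\beta(u,u'\lambda^*).
$$
The group $G$ acts on $\Lambda$ by conjugation, and this action commutes with~$*$.

{\it Step 2: $A$ centralizes~$F$.}
Let $F_0\subseteq F$ be the fixed ring of~$*$, which is again a product of fields. For each primitive idempotent $\epsilon$ of~$F_0$, the algebra $\epsilon F$ has dimension at most~$2$ over $\epsilon F_0$, and so has at most two automorphisms over it. Since $p$ is odd, it suffices to show that $A$ centralizes~$F_0$.

Otherwise some $a\in A$ acts on~$F_0$ with order~$p$. It either moves a primitive idempotent or induces an automorphism of order~$p$ on one of the fields. In both cases $(a-1)^{p-1}=1+a+\dots+a^{p-1}$ is nonzero on~$F_0$. As $p\geq5$, we conclude that $F_0\m^3\neq0$.

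From each $A$-orbit of primitive idempotents of~$F_0$ pick one, $\epsilon$, and pick a nonzero vector of $V\epsilon$ fixed by the stabilizer of~$\epsilon$ in~$A$. Let $w$ be the sum of the $A$-orbits of all these vectors. Then $A$ fixes~$w$, and $w\epsilon\neq0$ for every primitive idempotent~$\epsilon$ of~$F_0$. So $\lambda\mapsto w\lambda$ is an isomorphism of $A$-modules $F_0\to wF_0$. For $\lambda,\mu\in F_0$, the value $\beta(w\lambda,w\mu)=\beta(w,w\lambda\mu)$ is both antisymmetric and symmetric in $\lambda,\mu$. Hence $wF_0$ is isotropic. It contains a vector $v$ with $v\m^3\neq0$, and this contradicts Theorem~\ref{ThmReplacement}\eqref{ItemIsotropic}.

\smallskip
So $A$ lies in $N_0=C_N(F)$. This is a normal subgroup of~$G$ containing~$L$, and $N_0/L$ is a $p$-group.

{\it Step 3: $N_0$ acts on $V$ by elements of~$\Lambda$.}
The algebra $\Gamma=\End_L(V)$ is semisimple with center~$F$. Conjugation by $N_0$ induces a $p$-group of $F$-algebra automorphisms of~$\Gamma$. Its fixed ring is $\End_{N_0}(V)$, which is semisimple by Clifford's theorem.

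Suppose this $p$-group is nontrivial, and let $z$ be a central element of order~$p$ in it. By the Skolem--Noether theorem, $z$ is conjugation by a unit $u$ of~$\Gamma$. Because $|F^\times|$ is prime to~$p$, there is exactly one such $u$ with $u^p=1$. By uniqueness, $u$ is fixed by~$N_0$. It commutes with $\End_{N_0}(V)$, since $z$ fixes that ring. So $u-1$ is a nonzero central nilpotent element of a semisimple ring, which is impossible. Hence $N_0$ commutes with~$\Gamma$. The centralizer of $\Gamma$ in $\End_{\F_p}(V)$ is~$\Lambda$, so the step is proved.

{\it Step 4: $N_0$ centralizes~$Y'$.}
Let $g\in\Lambda$ be the image of an element of~$N_0$. Since conjugation by~$g$ commutes with~$*$, we have $g^*\lambda^*(g^*)^{-1}=g^{-1}\lambda^*g$ for all $\lambda\in\Lambda$. That is, $gg^*\in F^\times$. It follows that $g\mapsto gg^*$ is a homomorphism $N_0\to F^\times$. It is trivial on~$L$, and $N_0/L$ is a $p$-group, so it is trivial. Therefore
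$$
\beta(ug,u'g)=\beta(u,u'gg^*)=\beta(u,u')
$$
for all $u,u'\in V$. So $N_0$ fixes every commutator of two elements of~$Y$.

In particular $A$ centralizes $Y'$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorSolvable}]
The hypotheses imply $C_G(O_p(G))\leq O_p(G)$ \cite[Lemma~1.2.3]{HH}. Let $V$ be a chief factor inside $O_p(G)$. Then $H=G/C_G(V)$ has $O_p(H)=1$. A nonidentity $x\in H$ with $(x-1)^4=0$ would have order~$p$, and the Hall--Higman theorem rules this out. So $G$ is quartically stable.
\end{proof}

\section{Quartic Elements}
\label{SecLinear}

\noindent
In this section a linear transformation $x$ is called \emph{quartic} if $x\neq1$ and $(x-1)^4=0$. In characteristic $p\geq5$ such an $x$ has order~$p$.

\begin{theorem}
\label{ThmLinear}
Let $k$ be an algebraically closed field of characteristic $p\geq7$, and let $H$ be a finite subgroup of $\GL(V)$, where $V$ is a finite-dimensional $k$-space. If $H$ has a quartic element outside $O_p(H)$, then $H$ involves $\PSL_2(p)$.
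\end{theorem}

We use the classification of finite simple groups together with the following facts. Here $p\geq7$, and $\Kbar$ is a nonabelian simple group that does \emph{not} involve $\PSL_2(p)$. We count the Tits group as sporadic.

\begingroup
\renewcommand{\theenumi}{\alph{enumi}}
\begin{enumerate}
\item\label{FactAlt}
If $\Kbar$ is alternating or sporadic, then $p^2\nmid|\Kbar|$ and $p\nmid|\Out\Kbar|$. For alternating groups this follows from $\PSL_2(p)\leq A_{p+1}$. For sporadic groups see \cite{Atlas}.

\item\label{FactLie}
If $\Kbar$ is of Lie type, its characteristic $r$ is not~$p$. Also $p$ does not divide the order of the Weyl group of the underlying algebraic group, for otherwise $\Kbar$ would involve $A_{p+1}$. (For classical groups use the deleted permutation module, which has dimension at most~$p$ and carries an invariant form. For $E_7$ and $E_8$ with $p=7$, use the Weyl group.) Consequently the Sylow $p$-subgroups of $\Kbar$ are abelian, and every non-inner automorphism of order~$p$ is a field automorphism \cite[4.10.2, 2.5.12, 4.9.1]{GLS}.

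\item\label{FactEmbedded}
If $\Kbar$ has a strongly $p$-embedded subgroup, then its Sylow $p$-subgroups are cyclic. Indeed, by \cite[7.6.1]{GLS} the simple groups with a strongly $p$-embedded subgroup and noncyclic Sylow $p$-subgroups are $\PSL_2(p^a)$ with $a\geq2$, $\PSU_3(p^a)$, $A_{2p}$, and the Janko group $J_4$ for $p=11$. All of them involve $\PSL_2(p)$.

\item\label{FactSeven}
Suppose $p=7$ divides $|\Kbar|$. Then $\Kbar$ is the Janko group $J_1$, the Suzuki group $\mathrm{Sz}(8)$, or a group of Lie type without exceptional Schur multiplier. In $J_1$ and $\mathrm{Sz}(8)$, each element of order~$7$ normalizes a $2$-subgroup that it does not centralize \cite{Atlas}.

\item\label{FactSmall}
Suppose $p$ divides $|\Kbar|$, and $\Kbar$ has a nontrivial irreducible projective representation of degree~$d$ in characteristic~$p$. Then $d>4$. If $p=7$ and $d\leq8$, then $\Kbar$ is $\PSL_2(8)$ or $\PSL_2(13)$. These assertions are read from \cite{HM} and the bounds in \cite{LS}.
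\end{enumerate}
\endgroup

The tensor product argument in step~4 below follows Feit \cite{Feit}.

\begin{proof}[Proof of Theorem~\ref{ThmLinear}]
Take a counterexample with $|H|$ least, and a quartic element $x\notin O_p(H)$. The kernel of $H$ on the direct sum of the composition factors of~$V$ is $O_p(H)$. So minimality gives $O_p(H)=1$. It also gives
\begin{equation}
\label{EqProper}
\text{if $M<H$, then every quartic element of $M$ lies in $O_p(M)$.}
\end{equation}
Since $p-1>4$, the Hall--Higman theorem gives
\begin{equation}
\label{EqCoprime}
\text{$x$ centralizes every $p'$-subgroup of $H$ that it normalizes.}
\end{equation}

{\it Step 1: $H$ is quasisimple.}
The Fitting subgroup of~$H$ is a $p'$-group, so $x$ centralizes it. Hence $x$ fails to centralize some component~$K$. If $K^x\neq K$, then the $\gend{x}$-conjugates of a Sylow $2$-subgroup of~$K$ generate a $2$-group that violates \eqref{EqCoprime}. So $x$ normalizes~$K$, and $H=K\gend{x}$ by \eqref{EqProper}. Since $O_p(H)=1$, the center of~$K$ is a $p'$-group. Put $\Kbar=K/Z(K)$.

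If $x$ induces a non-inner automorphism, then by \eqref{FactAlt} and \eqref{FactLie} it induces a field automorphism of a group of Lie type in characteristic $r\neq p$. It then normalizes a Sylow $r$-subgroup of~$\Kbar$ without centralizing it. The preimage of this subgroup in~$K$ violates \eqref{EqCoprime}. So $H=KC_H(K)$. Here $C_H(K)$ is cyclic modulo its central subgroup $Z(K)$. It is therefore abelian, and so is a $p'$-group because $O_p(H)=1$. As $H/K$ is a $p$-group, $H=K$.

{\it Step 2: The Sylow $p$-subgroup $P$ containing $x$ is cyclic, and $M=N_K(P)$ is strongly $p$-embedded.}
By \eqref{FactAlt} and \eqref{FactLie}, $P$ is abelian. Let $X$ be the subgroup generated by the quartic elements of~$P$. For $1\neq R\leq P$, the proper subgroup $N_K(R)$ contains~$P$. By \eqref{EqProper}, its quartic elements are exactly those of~$P$, so it normalizes~$X$. Thus $N_K(X)$ is strongly $p$-embedded. By \eqref{FactEmbedded}, $P$ is cyclic, and hence $X=\gend{x}$.

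We must check that $P\normal N_K(X)$. This is clear in the cases of \eqref{FactAlt}, where $P=X$. In the Lie type case, the image $\bar x$ of~$x$ lies in no proper parabolic subgroup of~$\Kbar$. Otherwise it would centralize the unipotent radical by \eqref{EqCoprime}, whereas that radical contains its own centralizer. By the Borel--Tits theorem, $\bar x$ then commutes with no element of order~$r$. So the centralizer of its $p$-element lift to the universal version of $\Kbar$ is a maximal torus \cite[4.2.2]{GLS}. Hence $C_{\Kbar}(\bar x)$ is abelian and $C_K(x)$ is nilpotent, which gives $P\normal N_K(X)$. We note also that $C_K(x)$ is abelian if $\Kbar$ has no exceptional Schur multiplier.

\smallskip
From now on we replace $V$ by one of its nontrivial composition factors. The kernel of the action is then central, so $x$ remains quartic. Put $\Delta=x-1$.

{\it Step 3: Every $M$-endomorphism of $V$ is a scalar plus a map with image in $V\Delta^3$, and $|P|=p$.}
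Let $\varphi\in\End_M(V)$. Its relative trace from $M$ to~$K$ is a scalar, by Schur's lemma. The only coset of~$M$ fixed by~$x$ is $M$ itself. So this trace has the form
$$
\varphi+\sum_{i=0}^{p-1}x^{-i}\psi x^i
$$
for some linear map~$\psi$. In characteristic~$p$, the sum is a linear combination of maps $x\Delta^i\psi\Delta^j$ with $i+j=p-1$. The terms with $i\geq4$ vanish, and the others have $j\geq3$. This proves the first assertion. An $M$-endomorphism with image in $V\Delta^3$ has square zero. So $V$ is indecomposable for~$M$, and every nilpotent $M$-endomorphism has image in $V\Delta^3$.

Write $M=P\rtimes T$. By Maschke's theorem, the radical of $kP$ has a generator $\xi$ on which $T$ acts by a character with values in $\F_p^\times$. Then $\xi^{p-1}$ induces a nilpotent $M$-endomorphism of~$V$. With $q=|P|/p$, we obtain
$$
V\xi^{p-1}\subseteq V\Delta^3=V\xi^{3q}.
$$
If $q\geq p$, this forces $V\xi^{p-1}=0$, and then $V\Delta=V\xi^q=0$. That is false, so $|P|=p$.

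\smallskip
On any indecomposable $kM$-module, the Jordan blocks of $x$ all have the same size, because $P\normal M$. Say $x$ has $m$ blocks of size~$s$ on~$V$, where $2\leq s\leq4$.

{\it Step 4: $p=7$ and $s=4$.}
Otherwise $2s-1<p$. On $V\otimes V^*$, the element $x$ has $m^2$ blocks of each of the sizes $1,3,\dots,2s-1$. So the restriction to~$M$ has no projective summand. By the Green correspondence for trivial intersections \cite[\S10]{Alperin}, each indecomposable $kK$-summand of $V\otimes V^*$ stays indecomposable for~$M$. It therefore has blocks of just one size. The blocks of size~$1$ thus account for a $kK$-summand of dimension~$m^2$ on which $x$ acts trivially. The conjugates of~$x$ generate~$K$, so $K$ acts trivially on this summand too. Schur's lemma now gives $m=1$. So $\dim V\leq4$, contrary to~\eqref{FactSmall}.

{\it Step 5: Conclusion.}
By \eqref{FactSeven}, \eqref{EqCoprime} and step~2, the group $C=C_K(x)$ is abelian. Write $C=P\times C_0$, and note that $M/C$ is cyclic of some order $e$ dividing~$6$. Being indecomposable for~$M$, the module $V$ is induced from an eigenspace $V_\chi$ of~$C_0$. This eigenspace is indecomposable for the stabilizer $M_\chi$ of the character~$\chi$. Put $e'=|M_\chi:C|$.

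Since $M_\chi/C$ is cyclic, the simple $kM_\chi$-modules lying over $\chi$ are one-dimensional. Indecomposable $kM_\chi$-modules are uniserial, so $x$ has a single Jordan block on~$V_\chi$. Thus $m=e/e'$. The map $\xi^{e'}$ on $V_\chi$ commutes with $M_\chi$, and so induces a nilpotent $M$-endomorphism of~$V$. Step~3 gives $V_\chi\xi^{e'}\subseteq V_\chi\xi^3$. As $s=4$, this means $e'\geq3$.

Therefore $e\geq3$ and $\dim V=4m\leq8$. By \eqref{FactSmall}, $\Kbar$ is $\PSL_2(8)$ or $\PSL_2(13)$. But $e=2$ in both of these groups, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
Let $V$ be a chief factor of~$G$ inside $O_p(G)$. The group $G/C_G(V)$ has no nontrivial normal $p$-subgroup and does not involve $\PSL_2(p)$. After extending scalars, Theorem~\ref{ThmLinear} shows that it has no quartic element. So $G$ is quartically stable, and Theorem~\ref{ThmQuartic} applies.
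\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorFusion}]
The hypothesis implies that $\Fus$ is $\mathrm{Qd}(p)$-free. By a theorem of Kessar and Linckelmann \cite[Theorem~B]{KL}, Glauberman's subgroup $K^\infty(S)$ is then normal in~$\Fus$. This subgroup contains its centralizer in~$S$ \cite{GlobalLocal}, so $\Fus$ is constrained. By the model theorem \cite{BCGLO}, $\Fus$ is the fusion system of a group $G_0$ with Sylow $p$-subgroup~$S$ and $C_{G_0}(O_p(G_0))\leq O_p(G_0)$. Since $G_0/O_p(G_0)\cong\Out_\Fus(O_p(G_0))$, the group $G_0$ does not involve $\PSL_2(p)$. Theorem~\ref{ThmMain} gives $J(S)\normal G_0$, so $J(S)$ is normal in~$\Fus$. For the last assertion, take $\Fus$ to be the fusion system of~$G$.
\end{proof}

\section{Sharpness}
\label{SecSharp}

\noindent
Our examples all come from one construction. Let $p$ be odd and let $Q$ be extraspecial of order $p^{1+2n}$ and exponent~$p$. Take $H\leq\Sp_{2n}(p)$ with $O_p(H)=1$, and form $G=Q\rtimes H$. Then $Q=O_p(G)$ contains its centralizer. The abelian subgroups of~$Q$ are elementary, of order at most $p^{n+1}$.

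Suppose that $x\in H$ has order~$p$, and that its fixed space on $Q/Z(Q)$ is isotropic of dimension $n-1$. Then $A=\gend{x}\times C_Q(x)$ is elementary abelian of order $p^{n+1}$. Let $S$ be a Sylow $p$-subgroup containing~$A$. If $J(S)$ were normal, the subgroups defining it would lie in~$Q$. By their maximality they would be isomorphic to~$A$. Then $A$ would be one of them, although $A\not\leq Q$. So none of the five versions of $J(S)$ is normal in~$G$.

\begin{example}[Degree four is needed]
Let $p\geq5$ and $n=2$, and let $H=\SL_2(p)$ act on binary cubic forms. Each element of order~$p$ has a single Jordan block, of size~$4$. So $J(S)$ is not normal, although no element acts nontrivially with degree at most three on a chief factor inside~$Q$.
\end{example}

\begin{example}[Excluding $\SL_2(p)$ is not enough]
Let $p\geq5$ and $n=3$. Let $H=\PSL_2(p)$ act on $X\oplus X^*$, where $X$ is its $3$-dimensional orthogonal module. An element $x$ of order~$p$ has two Jordan blocks of size~$3$. Its fixed space lies in the image of $x-1$ and is orthogonal to that image, so it is isotropic. Hence $J(S)$ is not normal. The Sylow $2$-subgroups of~$G$ are dihedral, so $G$ does not involve $\SL_2(p)$.
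\end{example}

\begin{example}[The prime $5$]
Let $p=5$ and $n=2$, and take the subgroup $H=2^{1+4}_-\rtimes\mathbb{Z}/5$ of $\Sp_4(5)$. By the Hall--Higman theorem, an element of order~$5$ has a single Jordan block. So $G$ is a solvable group with $O_{5'}(G)=1$ in which $J(S)$ is not normal.
\end{example}

For $p=3$ and $p=2$, the familiar groups $\mathrm{Qd}(3)$ and $S_4$ are solvable and have $J(S)=S$. Thus $J(S)$ is normal in all $p$-solvable groups with $O_{p'}(G)=1$ if and only if $p\geq7$.

\end{document}
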